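\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\title{The Michael--Simon inequality in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the Michael--Simon inequality for surfaces of arbitrary
codimension in every finite-dimensional space with a $C^1$ norm, the area
being the Hausdorff measure. We also show that the inequality fails for
varifolds of dimension at least $100$, and that Allard's rectifiability
theorem fails already for $2$-varifolds in a four-dimensional normed space.
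\end{abstract}

\section{Definitions and results}

Throughout, $(X,F)$ is a real normed space of dimension $n$, and $F$ is of
class $C^1$ on $X\setminus\{0\}$. We call $F$ \emph{regular} if, on
$X\setminus\{0\}$, the function $F^2$ is $C^\infty$ and has positive
definite Hessian. The Hausdorff measure $\Hm^k$ of $F$ is normalized as
usual. It gives the unit ball of every $k$-dimensional subspace the volume
$\omega_k$ of the Euclidean unit ball \cite{Bu}.

A \emph{$k$-varifold} is a Radon measure $V$ on $X\times\mathrm{Gr}_k(X)$.
Its \emph{weight} $\mu_V$ is its projection to $X$, its \emph{mass} is
$\M(V)=\mu_V(X)$, and its (upper) \emph{density} at $x$ is
$$
\limsup_{r\to0}\frac{\mu_V(\{y\mid F(y-x)<r\})}{\omega_kr^k}.
$$
Conditions on the density are always meant $\mu_V$-almost everywhere.
Let $J_\sigma(T)$ be the factor by which a linear map $T:X\to X$ multiplies
the measure $\Hm^k$ of subsets of the $k$-plane $\sigma$. The
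\emph{first variation} of $V$ along a vector field $Y\in C_c^1(X,X)$ is
$$
\delta V(Y)=\int \frac{d}{dt}\Big|_{t=0}J_\sigma\bigl(I+t\,DY(x)\bigr)\,
dV(x,\sigma).
$$
We put $\|\delta V\|=\sup\{\delta V(Y)\mid F(Y)\le1\}$. If $\delta V$ is
locally a measure, $|\delta V|$ denotes its total variation measure. The
varifold is \emph{stationary} if $\delta V=0$.

\begin{example}[Submanifolds]\label{ex:sub}
A $k$-dimensional $C^1$ submanifold $\Sigma$ of locally finite area defines
the varifold $\Hm^k|_\Sigma\otimes\delta_{T_x\Sigma}$, of density $1$. Its
first variation is the derivative of the area along the flow of $Y$.
For smooth $F$ and smooth closed $\Sigma$, the number $\|\delta V\|$ is the
$L^1$ norm of the Finsler mean curvature studied in \cite{Sh}. Allowing
rectifiable sets $\Sigma$ and real multiplicities, one obtains the
\emph{rectifiable} varifolds.
\end{example}

\begin{example}[Product varifolds]\label{ex:prod}
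A Radon measure $\mu$ on $X$ and $k$-planes $\sigma_1,\dots,\sigma_l$ define
the varifold $\mu\otimes\frac1l\sum_j\delta_{\sigma_j}$, of weight $\mu$. If
$\mu\neq0$ and the planes are not all equal, it is not rectifiable.
\end{example}

Our first result has no hypothesis on the codimension, on the topology, or
on the shape of the unit ball.

\begin{theorem}\label{thm:main}
For every $n$ there is a constant $C(n)$ such that, in every
$n$-dimensional normed space with $C^1$ norm, every $2$-varifold of finite
mass and of density at least $1$ satisfies
$$
\M(V)^{1/2}\le C(n)\,\|\delta V\|.
$$
\end{theorem}

\begin{corollary}\label{cor}
Let $V$ be a $2$-varifold of density at least $1$ whose first variation is
locally a measure. The following statements hold with positive constants
$C,c$ depending only on $n$.
\begin{enumerate}
\item Every nonnegative $f\in C^1_c(X)$ satisfies the Sobolev inequality
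$$
\Bigl(\int f^2d\mu_V\Bigr)^{1/2}\le
C\Bigl(\int\bigl\|df_x|_\sigma\bigr\|\,dV(x,\sigma)+\int f\,d|\delta V|\Bigr).
$$
\item If $V$ is stationary, every ball of radius $r$ centered on the support
of $\mu_V$ has weight at least $cr^2$.
\end{enumerate}
Moreover, every compact $C^2$ surface $\Sigma\subset X$ which is stationary
in $X\setminus\partial\Sigma$ satisfies
$\Hm^2(\Sigma)\le C\,\Hm^1(\partial\Sigma)^2$.
\end{corollary}

Theorem \ref{thm:main} does not extend to varifolds of all dimensions.

\begin{theorem}\label{thm:high}
For every $k\ge100$ there are a regular norm on $\R^{3k-2}$ and a stationary
$k$-varifold of density $1$ whose weight is the measure $\Hm^k$ on a flat
strip $\R^{k-1}\times[0,1]$. In this space the ratio
$\M(V)^{(k-1)/k}/\|\delta V\|$ is unbounded on compactly supported
$k$-varifolds of density $1$.
\end{theorem}

The varifolds in Theorem \ref{thm:high} are of the kind described in
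Example \ref{ex:prod}. In Euclidean space, Allard's rectifiability theorem
\cite{Al1} says that a varifold of positive density whose first variation is
locally a measure is rectifiable. In normed spaces this fails even for
surfaces.

\begin{theorem}\label{thm:rect}
For every $k\ge2$ there are a regular norm on $\R^{2k}$ and a stationary
$k$-varifold of density $1$ which is not rectifiable.
\end{theorem}

For a Euclidean norm, the inequality $\M(V)^{(k-1)/k}\le C\|\delta V\|$
holds for all $k$, by the work of Allard \cite{Al1} and of Michael and Simon
\cite{MS}. Their proofs use the monotonicity formula, which is essentially a
property of the Euclidean area alone \cite{Al2}. It has been a long-standing
problem to decide for which other areas the inequality survives.
De Philippis and Pigati \cite{DP} proved it for surfaces in $\R^3$ and a
class of convex integrands containing those close to the Euclidean area.
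For the Hausdorff measure, Overath and von der Mosel \cite{OM} obtained
isoperimetric inequalities for minimal surfaces in Minkowski $3$-spaces.
Gromov's filling inequality \cite{Gr} holds in every normed space, but it
controls minimizers and says nothing about other critical points. To our
knowledge, neither the Michael--Simon inequality nor the rectifiability
theorem had been decided for general norms when both the dimension and the
codimension are at least $2$.

All three proofs use one object. Averaging over the unit sphere of a
$k$-plane $\sigma$ gives a canonical projection $P_\sigma$ of $X$ onto
$\sigma$, and the first variation sees the norm only through these
projections.
\begin{itemize}
\item For $k=2$ the projections have trace $2$ and norm at most $3/2$.
Hence every convex combination of them has rank at least $2$. This reduces
Theorem \ref{thm:main} to a statement about matrix-valued measures in
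Euclidean space.
\item The kernels of the projections can be prescribed with some freedom.
For $k\ge 2$ we make two kernels coincide. For $k\ge100$ we make the sum of
three projections have rank $k-1$.
\end{itemize}

\begin{remark}
The role of such ranks was discovered by De Philippis, De Rosa and Ghiraldin
\cite{DDG}. Their \emph{atomic condition}, which characterizes the integrands
obeying the rectifiability theorem, reads here as follows: every average of
the $P_\sigma$ has rank at least $k$, with equality only for the average over
a single plane. For the two-dimensional Hausdorff measure we thus prove the
first half of this condition and disprove the second. By a theorem of Burago
and Ivanov \cite{BI} this area is convex, and it is elliptic for regular
norms. We do not use their theorem.
\end{remark}

\section{The averaged projection}\label{sec:proj}

Let $\sigma\subset X$ be a $k$-plane, with unit ball $B_\sigma$ and unit
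sphere $S_\sigma$. The \emph{cone measure} $\nu_\sigma$ is the distribution
of $x/F(x)$, where $x$ is uniformly distributed in $B_\sigma$. In polar
coordinates, every positive continuous function $G$ on
$\sigma\setminus\{0\}$ which is homogeneous of degree one satisfies
\begin{equation}\label{polar}
\operatorname{vol}\{G\le1\}=\operatorname{vol}(B_\sigma)\int G^{-k}d\nu_\sigma .
\end{equation}
We define the linear map $P_\sigma:X\to X$ by
\begin{equation}\label{P}
P_\sigma v=k\int_{S_\sigma}dF_x(v)\,x\;d\nu_\sigma(x).
\end{equation}

\begin{proposition}\label{prop:P}
The map $P_\sigma$ is a projection onto $\sigma$. Its operator norm with
respect to $F$ is at most $(k+1)/2$, and
\begin{equation}\label{var}
\delta V(Y)=\int\tr\bigl(DY(x)P_\sigma\bigr)\,dV(x,\sigma).
\end{equation}
\end{proposition}

\begin{proof}
Let $T:X\to X$ be linear. For small $t$, the map $I+tT$ sends the set
$\{x\in\sigma\mid F(x+tTx)\le1\}$ onto the unit ball of a $k$-plane, which
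has measure $\omega_k$. By (\ref{polar}),
$$
J_\sigma(I+tT)=\Bigl(\int F(x+tTx)^{-k}d\nu_\sigma(x)\Bigr)^{-1}.
$$
The derivative at $t=0$ is $k\int dF_x(Tx)\,d\nu_\sigma=\tr(TP_\sigma)$,
which proves (\ref{var}). If $T\sigma\subset\sigma$, then
$J_\sigma(I+tT)=\det(I+tT|_\sigma)$, so $\tr(TP_\sigma)=\tr(T|_\sigma)$.
Since $P_\sigma$ takes values in $\sigma$ and $T|_\sigma$ is arbitrary,
$P_\sigma$ is the identity on $\sigma$.

Let $F(v)\le1$, and let $\xi$ be a linear functional of norm $1$ on $\sigma$.
Since $|dF_x(v)|\le1$,
$$
\xi(P_\sigma v)\le k\int|\xi|\,d\nu_\sigma
=\frac{k+1}{\operatorname{vol}(B_\sigma)}\int_{B_\sigma}|\xi(x)|\,dx .
$$
By the Brunn--Minkowski inequality and the symmetry of $B_\sigma$, the
distribution of $|\xi|$ on $B_\sigma$ has a nonincreasing density on $[0,1]$.
Its mean is therefore at most $1/2$.
\end{proof}

\begin{remark}\label{rem:rank}
Let $k=2$. By John's theorem \cite{Jo} there is a Euclidean norm with
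$F\le|\cdot|\le\sqrt n\,F$. Denote by $|A|$ the corresponding
Hilbert--Schmidt norm of an endomorphism $A$, and by $s_2(A)$ its second
largest singular value. Then every $A$ in the closed convex hull of the
$P_\sigma$ satisfies
\begin{equation}\label{Lambda}
|A|\le\Lambda,\qquad s_2(A)\ge1/\Lambda,
\end{equation}
with $\Lambda=4n$. The first inequality follows from
$|P_\sigma|\le\frac32\sqrt{2n}$. For the second, choose $B$ of rank at most
one such that $A-B$ has Euclidean operator norm $s_2(A)$. The trace of $B$ is
an eigenvalue of $B$, so it is bounded by the $F$-operator norm of $B$. Hence
$$
2=\tr B+\tr(A-B)\le\tfrac32+\sqrt n\,s_2(A)+n\,s_2(A).
$$
\end{remark}

\begin{remark}\label{rem:prod}
For the varifold of Example \ref{ex:prod}, put $A=\frac1l\sum_jP_{\sigma_j}$.
Then $\delta V(Y)=\int\tr(DY\,A)\,d\mu$, and the integrand involves only
derivatives of $Y$ along the image of $A$. Thus $V$ is stationary whenever
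$\mu$ is invariant under translations by this image.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}

In Sections \ref{sub:plane}--\ref{sub:tree} all balls and norms are
Euclidean. Fix $\Lambda\ge1$, a closed convex set $\mathcal K$ of
$n\times n$ matrices satisfying (\ref{Lambda}), and a Borel map
$P:\R^n\to\mathcal K$. For a finite measure $\mu\ne0$ on $\R^n$ we write
\begin{gather*}
m(\mu)=\mu(\R^n),\qquad A(\mu)=\frac1{m(\mu)}\int P\,d\mu\in\mathcal K,
\qquad \Theta(\mu,x)=\limsup_{r\to0}\frac{\mu(B(x,r))}{r^2},\\
d(\mu)=\sup\Bigl\{\int\tr(DY\,P)\,d\mu\ \Big|\ Y\in C^1_c,\ |Y|\le1\Bigr\}.
\end{gather*}

\begin{proposition}\label{prop:an}
If $\Theta(\mu,x)\ge1$ for $\mu$-almost every $x$, then
$m(\mu)\le C\,d(\mu)^2$, where $C$ depends only on $n$ and $\Lambda$.
\end{proposition}

We first show that a measure with bounded $d(\mu)$ cannot be made of very
small pieces on which $P$ has almost the same mean. We then show that a
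counterexample to Proposition \ref{prop:an} would contain such a measure.

\subsection{Step 1: Concentration forces the mean to change}\label{sub:plane}

We project to a plane, as in \cite{DP}, and use a weak type estimate in the
manner of Allard \cite{Al3} and of De Philippis and Rindler \cite{DR}. Recall
that the Beurling transform $S$ on $\mathbb C$ is the principal value
convolution with $-1/(\pi z^2)$. It satisfies
$\operatorname{area}\{|Sf|>t\}\le C\|f\|_1/t$, see \cite[Ch.~II]{St}.

\begin{lemma}\label{lem:plane}
For every $K>0$ there is $\eps=\eps(n,\Lambda,K)>0$ with the following
property. No probability measure $\mu$ on the unit ball with $d(\mu)\le K$
is a finite sum $\mu_0+\sum_{a\ge1}\mu_a$ of nonnegative measures such that
each $\mu_a$, $a\ge1$, is nonzero and supported in a ball of radius $r_a>0$,
and
$$
\mu_0(\R^n)\le\eps,\qquad\sum_{a\ge1}r_a^2\le\eps,\qquad
\sum_{a\ge1}m(\mu_a)\,|A(\mu_a)-A(\mu)|^2\le\eps .
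$$
\end{lemma}

\begin{proof}
Suppose that such $\mathcal K,P,\mu,\mu_a$ exist for a sequence $\eps\to0$.
Constants $C$ below depend only on $n,\Lambda,K$. Put $A=A(\mu)$. By
(\ref{Lambda}) there are vectors $e_1,e_2$ of length at most $\Lambda$ such
that $Ae_1,Ae_2$ are orthonormal. Put
$$
z(x)=\langle x,Ae_1\rangle+i\langle x,Ae_2\rangle,\qquad e=(e_1+ie_2)/2,
$$
and extend $z$ and $\bar z$ complex linearly to $\mathbb C^n$. Then
$\bar z(Ae)=1$ and $z(Ae)=0$.

Let $\alpha$ and $\beta$ be the images under $z:\R^n\to\mathbb C$ of the
complex measures $\bar z(Pe)\mu$ and $z(Pe)\mu$. Define $\alpha_a,\beta_a$
from $\mu_a$ in the same way. For $Y=(f\circ z)\,e$ we have
$$
\int\tr(DY\,P)\,d\mu=\int\bar\partial f\,d\alpha+\int\partial f\,d\beta .
$$
Hence $g=\bar\partial\alpha+\partial\beta$ is a measure of total variation at
most $C$. We convolve all these planar measures with one mollifier of radius
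less than $1$ and less than every $r_a$, and keep the notation. Now
$\alpha,\beta,g$ are smooth and supported in $\{|z|\le2\}$. For $a\ge1$, the
functions $\alpha_a,\beta_a$ are supported in a disc $D_a$ of radius $2r_a$.
Consider the Cauchy transform
$$
h=\frac1{\pi z}*g=\alpha+S\beta .
$$
By Young's inequality, $h$ is bounded in $L^{3/2}(\{|z|\le3\})$.

We claim that $h\to0$ in measure. For $a\ge1$ put
$c_a=\int\beta_a=m(\mu_a)\,z\bigl((A(\mu_a)-A)e\bigr)$. By the
Cauchy--Schwarz inequality, $\sum|c_a|\le C\sqrt\eps$. Choose smooth
probability densities $\kappa_a$ supported in $D_a$. Let $U$ be the union of
the discs $D_a$, each enlarged about its center by the factor $\eps^{-1/4}$.
The area of $U$ is at most $C\sqrt\eps$. Outside $U$,
$$
h=\alpha_0+S\Bigl(\beta_0+\sum_{a\ge1}c_a\kappa_a\Bigr)
+\sum_{a\ge1}S(\beta_a-c_a\kappa_a).
$$
The first term tends to zero in $L^1$. The second tends to zero in measure by
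the weak type estimate. The function $\beta_a-c_a\kappa_a$ has integral zero
and $L^1$ norm at most $Cm(\mu_a)$. Its Beurling transform is thus bounded by
$Cm(\mu_a)r_a/s^3$ at distance $s\ge4r_a$ from the center of $D_a$. So the
third term has $L^1$ norm at most $C\eps^{1/4}$ outside $U$, and the claim
follows.

Together with the $L^{3/2}$ bound, the claim gives $h\to0$ in
$L^1(\{|z|\le3\})$. Take a smooth $\chi$ supported in $\{|z|<3\}$ and equal
to $1$ near $\{|z|\le2\}$. Since $\bar\partial h=g$,
$$
1=\int\alpha=-\int\bar z\,g=\int h\,\bar\partial(\bar z\chi)\longrightarrow0,
$$
a contradiction.
\end{proof}

\subsection{Step 2: Cutting a measure at a given density}

\begin{lemma}\label{lem:cut}
Let $\mu$ be a finite measure of mass $m>0$, and let $\lambda,b>0$. There are
finitely many balls $B_a$ of radii $r_a$, and smooth functions $\psi_a\ge0$
supported in $B_a$ with $\sum\psi_a\le1$, such that
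\begin{enumerate}
\item[(a)] $\sum\psi_a=1$ on $\{\Theta(\mu,\cdot)>\lambda\}$, except on a set
of measure at most $bm$;
\item[(b)] $\mu(B_a)\le\lambda r_a^2$ and $\lambda\sum r_a^2\le16m$;
\item[(c)] $\sum r_a\int|\nabla\psi_a|\,d\mu\le256m$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Theta(\mu,x)>\lambda$, there is a largest $s=s(x)>0$ with
$\mu(B(x,s))\ge\lambda s^2$. Choose a compact subset of
$\{\Theta(\mu,\cdot)>\lambda\}$ which misses at most $bm$ of its measure. By
the Vitali covering lemma, there are finitely many disjoint balls
$B(x_a,s_a)$, with $s_a=s(x_a)$ and $s_1\ge s_2\ge\dots$, whose triples cover
this compact set. Put $r_a=4s_a$ and $B_a=B(x_a,r_a)$. The maximality of
$s_a$ and the disjointness give (b).

Choose smooth functions $0\le\chi_a\le1$ supported in $B_a$, equal to $1$ on
$B(x_a,3s_a)$, with $|\nabla\chi_a|\le8/r_a$. The functions
$\psi_a=\chi_a\prod_{c<a}(1-\chi_c)$ satisfy (a), and
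$$
r_a|\nabla\psi_a|\le r_a|\nabla\chi_a|
+\sum_{c<a}r_c|\nabla\chi_c|\;\chi_a\prod_{c<c'<a}(1-\chi_{c'}).
$$
For fixed $c$ we have $\sum_{a>c}\chi_a\prod_{c<c'<a}(1-\chi_{c'})\le1$.
Hence $\sum r_a|\nabla\psi_a|\le16\sum\mathbf 1_{B_a}$, and (c) follows from
(b).
\end{proof}

If $d(\mu)<\infty$, the functional $Y\mapsto\int\tr(DY\,P)\,d\mu$ is a vector
measure of total variation $d(\mu)$. We apply it to the fields $\psi_aY$ and
use $\tr(D(\psi_aY)P)=\psi_a\tr(DY\,P)+d\psi_a(PY)$. With (c) this gives
\begin{equation}\label{div}
\sum_ar_a\,d(\psi_a\mu)\le\bigl(\max_ar_a\bigr)\,d(\mu)+256\Lambda m.
\end{equation}

\subsection{Step 3: Proof of Proposition \ref{prop:an}}\label{sub:tree}

Take $\eps$ from Lemma \ref{lem:plane} with $K=2048\Lambda$. Choose an
integer $J\ge8\Lambda^2/\eps$ and put
$$
L=\max(64,16/\eps),\qquad b=\frac1{34J},\qquad\lambda_j=L^{j-J}b^J .
$$
Let $m=m(\mu)$. We assume $d(\mu)^2\le\lambda_0m$ and derive a contradiction.

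We construct a finite tree with generations $0,\dots,J+1$. Each vertex $w$
carries a nonzero measure $\mu_w=\phi_w\mu$, with $\phi_w$ smooth, and a
radius $r_w$. We abbreviate $m(\mu_w),A(\mu_w),d(\mu_w)$ by $m_w,A_w,d_w$.
The root carries $\mu$ and the radius $\sqrt{m/\lambda_0}$. For $w$ of
generation $j\le J$, we apply Lemma \ref{lem:cut} to $\mu_w$,
$\lambda_{j+1}$ and $b$. The children of $w$ carry the nonzero measures among
the $\psi_a\mu_w$, with the radii $r_a$. We write $c\prec w$ if $c$ is a
child of $w$. Each generation has total mass at most $m$. We need four
estimates.

\medskip\noindent\emph{Radii.}
In generation $j$ we have $m_w\le\lambda_jr_w^2$. Hence, by (b),
\begin{equation}\label{radii}
\sum_{c\prec w}r_c^2\le\frac{16m_w}{\lambda_{j+1}}\le\frac{16}{L}\,r_w^2
\le\min(\eps,\tfrac14)\,r_w^2 .
\end{equation}

\medskip\noindent\emph{First variations.}
Let $D_j$ be the sum of $r_wd_w$ over generation $j$. Our assumption says
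$D_0\le m$. By (\ref{div}) and (\ref{radii}),
$D_{j+1}\le D_j/2+256\Lambda m$. Thus $D_j\le512\Lambda m$ for all $j$.

\medskip\noindent\emph{Masses.}
For $w$ of generation $j$ put $G_w=\{\phi_w\ge b^j\}$. If $j<J$, then
$\Theta(\mu_w,\cdot)\ge b^j>\lambda_{j+1}$ almost everywhere on $G_w$. By (a)
and (b),
$$
\sum_{c\prec w}\mu_c(G_c)\ge\sum_a\int_{G_w\cap\{\psi_a\ge b\}}\psi_a\,d\mu_w
\ge\mu_w(G_w)-bm_w-b\sum_a\mu_w(B_a)\ge\mu_w(G_w)-17bm_w .
$$
So each of the generations $1,\dots,J$ has mass at least $m-17bJm=m/2$.

\medskip\noindent\emph{Means.}
Put $e_w=m_w-\sum_{c\prec w}m_c$ and $v_w=\sum_{c\prec w}m_c|A_c-A_w|^2$.
The matrix $A_w$ is the weighted mean of the $A_c$, with weights $m_c$, and
of one more element of $\mathcal K$, with weight $e_w$. Therefore
$$
v_w\le\sum_{c\prec w}m_c|A_c|^2+\Lambda^2e_w-m_w|A_w|^2 .
$$
From now on, sums over $w$ run over the generations $1,\dots,J$. The numbers
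$e_w$ and the masses in generation $J+1$ add up to at most $m$. By
telescoping, $\sum_wv_w\le\Lambda^2m$.

\medskip
The last three estimates give
$$
\sum_w\Bigl(\frac{r_wd_w}{2048\Lambda}
+\frac{J(v_w+\Lambda^2e_w)}{8\Lambda^2}\Bigr)
\le\frac{Jm}4+\frac{Jm}4\le\sum_wm_w .
$$
Hence some $w$ satisfies $r_wd_w\le Km_w$, $v_w\le\eps m_w$ and
$e_w\le\eps m_w$. The measure $\mu_w$ is supported in a ball of radius $r_w$.
Map this ball to the unit ball by a translation and a dilation, and divide
the measure by $m_w$. This replaces $d_w$ by $r_wd_w/m_w\le K$. In view of
(\ref{radii}), the children of $w$ now give a decomposition excluded by
Lemma \ref{lem:plane}. Proposition \ref{prop:an} follows, with
$C=1/\lambda_0$. \qed

\subsection{Step 4: Return to varifolds}

Let $V\neq0$ be as in Theorem \ref{thm:main}. Take the Euclidean norm of
Remark \ref{rem:rank}, and let $\mathcal K$ be the closed convex hull of the
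$P_\sigma$. Disintegrate $V=\mu_V\otimes V_x$ and put
$P(x)=\int P_\sigma\,dV_x(\sigma)\in\mathcal K$. Since $F\le|\cdot|$, formula
(\ref{var}) gives $d(\mu_V)\le\|\delta V\|$. Since $|\cdot|\le\sqrt n\,F$, we
have $\Theta(n\mu_V,\cdot)\ge1$ almost everywhere. Proposition
\ref{prop:an}, applied to $n\mu_V$ with $\Lambda=4n$, proves Theorem
\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
For a $C^1$ function $g\ge0$, Proposition \ref{prop:P} gives
\begin{equation}\label{cutoff}
\|\delta(gV)\|\le\int g\,d|\delta V|
+\frac32\int\bigl\|dg_x|_\sigma\bigr\|\,dV .
\end{equation}
For $t>0$, let $V_t$ be the restriction of $V$ to the open set $\{f>t\}$. It
has density at least $1$. Put $u(t)=\int_{\{f>t\}}\|df_x|_\sigma\|\,dV$. In
(\ref{cutoff}) take for $g$ a function of $f$ which rises from $0$ to $1$ on
$[t,t+s]$ with slope at most $2/s$, and let $s\to0$. With Theorem
\ref{thm:main} we get, for almost every $t$,
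$$
\mu_V(\{f>t\})^{1/2}\le C\|\delta V_t\|
\le C\bigl(|\delta V|(\{f>t\})-3u'(t)\bigr).
$$
The first statement follows by integration, because
$\|f\|_{L^2}\le\int_0^\infty\mu_V(\{f>t\})^{1/2}dt$.

If $V$ is stationary, let $m(r)>0$ be the weight of the ball of radius $r$
about a point of the support. The same argument, applied to the distance from
this point, gives $m^{1/2}\le Cm'$ almost everywhere. Hence $m(r)\ge cr^2$.

For the last statement, take $g$ vanishing near $\partial\Sigma$, equal to
$1$ outside the $s$-neighborhood of $\partial\Sigma$, with $\|dg\|\le C/s$.
For small $s$ the area of $\Sigma$ in this neighborhood is at most
$Cs\,\Hm^1(\partial\Sigma)$. The first term in (\ref{cutoff}) is absent, so
$s\to0$ gives $\|\delta V\|\le C\,\Hm^1(\partial\Sigma)$ for the varifold of
$\Sigma$. Theorem \ref{thm:main} completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:high} and \ref{thm:rect}}

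\subsection{Prescribing the differential of a norm}

By (\ref{P}), the projection $P_\sigma$ depends only on $F$ and $dF$ along
$\sigma$. The next lemma prescribes these data. We use the standard fact that
every norm is a limit of regular norms, uniformly on bounded sets.

\begin{lemma}\label{lem:norm}
Let $\sigma_1,\dots,\sigma_l$ be $k$-planes in a vector space $X$, with
$\sigma_i\cap\sigma_j=0$ for $i\ne j$. Let $N_j$ be a regular norm on
$\sigma_j$, with unit sphere $S_j$. Let $\theta_j:S_j\to X^*$ be smooth odd
maps such that, for all $x\in S_j$,
$$
\theta_j(x)|_{\sigma_j}=(dN_j)_x,\qquad
\theta_j(x)(y)<1\quad\text{for } y\in S_i,\ i\ne j .
$$
Then there is a regular norm $F$ on $X$ with $F=N_j$ and $dF=\theta_j$ on
$S_j$ for every $j$.
\end{lemma}

\begin{proof}
Consider the seminorms $F_j(v)=\max_{x\in S_j}\theta_j(x)(v)$. For
$v\in\sigma_j\setminus\{0\}$ the maximum is attained only at $x=v/N_j(v)$,
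and it is nondegenerate because $N_j$ is regular. Hence $F_j$ is smooth near
$\sigma_j\setminus\{0\}$, with $F_j=N_j$ and $dF_j=\theta_j$ on $S_j$.
Moreover, $F_j<1$ on $S_i$ for $i\ne j$.

Let $d_j$ be the distance to $\sigma_j$ in some Euclidean metric, and put
$E_s=\max_j(F_j^2+sd_j^2)$. For $s>0$ this is the square of a norm. Fix $s$
so small that, near $\sigma_j\setminus\{0\}$, both $E_s$ and $E_{2s}$ are
given by the $j$-th term. On $\sigma_j\setminus\{0\}$ the Hessians of $F_j^2$
and $d_j^2$ are nonnegative. The first is positive definite on $\sigma_j$,
and the second has kernel $\sigma_j$. So $E_s$ is smooth with positive
definite Hessian on an open cone $U$ containing
$Z=\bigcup\sigma_j\setminus\{0\}$.

We have $E_{2s}=E_s$ on $Z$, and $E_{2s}>E_s$ at all other nonzero points.
Approximate a multiple of $E_{2s}$, with factor slightly less than $1$, by
the square $E$ of a regular norm. We can do this so that, for some $c>1$, we
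have $E_s>cE$ on $Z$ and $E>cE_s$ at the nonzero points outside $U$. Let
$\kappa$ be a smooth probability density with mean $1$, supported in
$(1/c,c)$. The function
$$
\Phi(a,b)=\int\max(a,tb)\,\kappa(t)\,dt\qquad(a,b>0)
$$
is smooth, convex, homogeneous of degree one and nondecreasing in each
variable. It equals $\max(a,b)$ unless $1/c<a/b<c$.

Put $F^2=\Phi(E_s,E)$. This function equals $E_s$ near $Z$, and it equals $E$
near every nonzero point outside $U$. On $U$ it is smooth, and its Hessian is
at least $\Phi_aD^2E_s+\Phi_bD^2E>0$.
\end{proof}

From now on we identify vectors and covectors in coordinate spaces, and write
$xy^T$ for the map $v\mapsto\langle y,v\rangle x$. We shall use one more
observation. Let $N,N'$ be norms on $\R^q$, and let $\nu$ be the cone measure
of $N$. Suppose that both norms are invariant under a group of orthogonal
maps with which only scalar matrices commute. Then
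\begin{equation}\label{schur}
q\int x\,\nabla N'(x)^T\,d\nu(x)=\Bigl(\int N'\,d\nu\Bigr)I .
\end{equation}
Indeed, the left side commutes with the group, and the traces agree by
Euler's identity. No smoothness is needed, since $\nabla N'$ exists
$\nu$-almost everywhere.

\subsection{Two planes: proof of Theorem \ref{thm:rect}}

Choose two different regular norms $N_1,N_2$ on $\R^k$, invariant under
signed permutations of the coordinates, whose unit balls have the same
volume. Let $\nu_1,\nu_2$ be their cone measures. By (\ref{polar}),
$\int N_2^{-k}d\nu_1=\int N_1^{-k}d\nu_2=1$. The integrands are not constant,
so Jensen's inequality gives
$$
t_1:=\int N_2\,d\nu_1>1,\qquad t_2:=\int N_1\,d\nu_2>1 .
$$
Let $\sigma_1,\sigma_2$ be the two summands of $X=\R^k\oplus\R^k$, with the
norms $N_1,N_2$. Lemma \ref{lem:norm} applies to
$$
\theta_1=(dN_1,\ dN_2/t_1),\qquad\theta_2=(dN_1/t_2,\ dN_2).
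$$
For the resulting norm, (\ref{P}) and (\ref{schur}) give
$P_{\sigma_1}(v,w)=(v+w,0)$ and $P_{\sigma_2}(v,w)=(0,v+w)$. The image of
$P_{\sigma_1}+P_{\sigma_2}$ is the diagonal $\Delta$. By Remark
\ref{rem:prod}, the varifold
$\Hm^k|_\Delta\otimes\frac12(\delta_{\sigma_1}+\delta_{\sigma_2})$ is
stationary. It has density $1$ and is not rectifiable. \qed

\subsection{Three planes: proof of Theorem \ref{thm:high}}

The strict inequalities $t_j>1$ left some room in the hypothesis of Lemma
\ref{lem:norm}. In high dimensions there is enough room to lower the rank.
Write $k=2+p+q$ with $0\le p\le3$ and $q=4m$. Since $k\ge100$, we have
$m\ge24$.

\subsubsection{Three projections whose sum has rank $k-1$}

Let $u_1,u_2,u_3\in\R^2$ be unit vectors with sum zero, and let $v_j=Ru_j$,
where $R$ is the rotation by $\pi/2$. Put $G_j=3u_jv_j^T+v_ju_j^T$. This
matrix has operator norm $3$. On $\R^2\otimes\R^2$, the map
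$$
Q_j=u_ju_j^T\otimes I+u_jv_j^T\otimes G_j
$$
is a projection onto $u_j\otimes\R^2$. We claim that $Q_1+Q_2+Q_3$ has rank
one. Put
$$
T_j=u_jv_j^T+v_ju_j^T,\qquad
Z_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
Z_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
Then $u_jv_j^T=\frac12(T_j-R)$ and $G_j=2T_j-R$. Moreover,
$\sum u_ju_j^T=\frac32I$, $\sum T_j=0$, and
$\sum T_j\otimes T_j=\frac32(Z_1\otimes Z_1+Z_2\otimes Z_2)$. Hence
$$
\sum_jQ_j=\tfrac32\,(I\otimes I+R\otimes R+Z_1\otimes Z_1+Z_2\otimes Z_2)
=3\,\omega\omega^T,\qquad\omega=e_1\otimes e_1+e_2\otimes e_2,
$$
where $e_1,e_2$ is the standard basis. This proves the claim.

Let $W=\R^p\oplus\R^q$ and $X=(\R^2\otimes\R^2)\oplus W\oplus W\oplus W$, so
that $\dim X=3k-2$. For $w\in W$, denote by $w^{(j)}$ its copy in the $j$-th
summand $W$. The $k$-planes
$$
\sigma_j=\{u_j\otimes a+(z,y)^{(j)}\mid a\in\R^2,\ z\in\R^p,\ y\in\R^q\}
$$
meet pairwise only in $0$. We use $(a,z,y)$ as coordinates on each of them.
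Define projections $P_j$ onto $\sigma_j$ by
$$
P_j(s,w_1,w_2,w_3)=Q_js+(w_1+w_2+w_3)^{(j)}.
$$
Their sum has rank $1+\dim W=k-1$. It remains to find a regular norm with
$P_{\sigma_j}=P_j$.

\subsubsection{Three cubes}

On $\R^4$ consider the norms
$$
\rho_1(y)=\max_i|y_i|,\qquad
\rho_2(y)=\max_{\epsilon\ \mathrm{even}}\tfrac12\langle\epsilon,y\rangle,\qquad
\rho_3(y)=\max_{\epsilon\ \mathrm{odd}}\tfrac12\langle\epsilon,y\rangle,
$$
where $\epsilon\in\{\pm1\}^4$ has an even, respectively odd, number of minus
signs. The reflections in the hyperplanes orthogonal to $(1,0,0,0)$ and to
$(1,1,1,1)$ permute these norms by the transpositions $(23)$ and $(13)$. On
$\R^q=(\R^4)^m$, let $M_j$ be the maximum of $\rho_j$ over the $m$ blocks.
By symmetry, the mean $t$ of $M_i$ with respect to the cone measure of $M_j$
is the same for all $i\ne j$. We claim that
\begin{equation}\label{t}
t>7/5 .
\end{equation}
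For $1\le s\le2$, the subset $\{\rho_2>s\}$ of $[-1,1]^4$ consists of eight
disjoint corner simplices with legs $4-2s$. Its relative volume is
$(2-s)^4/3$. The number $t$ is at least the mean of $M_2$ over $[-1,1]^q$.
Since $m\ge24$ and $\int_0^\infty e^{-u^4}du<1$, we obtain
$$
t\ge2-\Bigl(\frac23\Bigr)^m-\int_0^1\Bigl(1-\frac{u^4}3\Bigr)^mdu
\ge2-\Bigl(\frac23\Bigr)^m-\Bigl(\frac3m\Bigr)^{1/4}>\frac75 .
$$

All three norms $M_j$ are invariant under permutations of the blocks, and
under permutations and even sign changes of the coordinates in any one block.
Only scalar matrices commute with all these maps. So (\ref{schur}) applies to
each pair $M_j,M_i$.

\subsubsection{The norm}

Give $\sigma_j$ the norm
$$
N_j(a,z,y)=\max\bigl(|a|,\ \|z\|_\infty,\ M_j(y)\bigr),
$$
with unit sphere $S_j$ and cone measure $\nu_j$. The dual norm is the sum of
the three dual norms. The open subset
$O_j=\{|a|<1,\ \|z\|_\infty<1\}$ of $S_j$ has measure $q/k$. Conditioned on
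$O_j$, the variables $a,z,y$ are independent. The first two are uniform in
the disc and in the cube, so the means of $aa^T$ and $zz^T$ are $I/4$ and
$I/3$. The third is distributed according to the cone measure of $M_j$.

Define an odd map $\eta_j:S_j\to\sigma_j^\perp$ by $\eta_j=0$ outside $O_j$,
and almost everywhere on $O_j$ by
$$
\eta_j(a,z,y)=\frac4q\,v_j\otimes G_j^Ta
+\sum_{i\ne j}\Bigl(\frac3q\,z,\ \frac1t\,\nabla M_i(y)\Bigr)^{(i)} .
$$
Let $\Pi_j$ be the orthogonal projection onto $\sigma_j$. Then
\begin{equation}\label{moment}
\Pi_j+k\int x\,\eta_j(x)^T\,d\nu_j(x)=P_j .
\end{equation}
Indeed, the terms mixing two of the variables $a,z,y$ have mean zero. By the
second moments above and by (\ref{schur}), the integral term sends
$v_j\otimes b$ to $u_j\otimes G_jb$, and $w^{(i)}$ to $w^{(j)}$ for $i\ne j$.
It vanishes on $\sigma_j$. These are the values of $P_j-\Pi_j$.

For $i\neq j$ we have $|\langle v_j,u_i\rangle|=\sqrt3/2$. By (\ref{t}), the
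restriction of $\eta_j(x)$ to $(\sigma_i,N_i)$ therefore has norm at most
\begin{equation}\label{room}
\frac{\sqrt3}2\cdot\frac{12}q+\frac{3p}q+\frac1t
<\frac{20}{96}+\frac57<0.93 .
\end{equation}

We now make these data smooth. Fix a small $\delta>0$, and extend $\eta_j$ to
$\sigma_j\setminus\{0\}$ so that it is constant on rays. Multiply it by an
even cutoff function and mollify it on the Euclidean unit sphere. This gives
a smooth odd map $\tilde\eta_j$, constant on rays, whose support meets $S_j$
in a compact subset of $O_j$. The bound (\ref{room}) persists by convexity,
and we can arrange that (\ref{moment}) holds up to an error less than
$\delta$.

Next, let $\tilde N_j$ be regular norms tending to $N_j$, with unit spheres
$\tilde S_j$ and cone measures $\tilde\nu_j$. Eventually the error in
(\ref{moment}), computed with $\tilde\eta_j$ and $\tilde\nu_j$, is less than
$2\delta$. The matrices $\int xx^Td\tilde\nu_j$ are uniformly positive
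definite on $\sigma_j$. So there are linear maps
$L_j:\sigma_j\to\sigma_j^\perp$ of norm $O(\delta)$ with
\begin{equation}\label{exact}
\Pi_j+k\int x\,\bigl(\tilde\eta_j(x)+L_jx\bigr)^T\,d\tilde\nu_j(x)=P_j .
\end{equation}
For $x\in\tilde S_j$ put
$$
\theta_j(x)=(d\tilde N_j)_x\circ\Pi_j+\tilde\eta_j(x)+L_jx .
$$

We check the inequality required in Lemma \ref{lem:norm}. Let $i\ne j$. The
map $\Pi_j$ sends the point $(a,z,y)$ of $\sigma_i$ to the point $(-a/2,0,0)$
of $\sigma_j$. Hence the first summand of $\theta_j(x)$ has norm
$\frac12|\partial_a\tilde N_j(x)|$ on $(\sigma_i,N_i)$. As
$\tilde N_j\to N_j$, this is at most $\frac12+o(1)$ everywhere. It is $o(1)$
uniformly on the support of $\tilde\eta_j$, because the functions
$\tilde N_j$ are convex and their limit is independent of $a$ near this
support. Thus $\theta_j(x)$ has norm at most $0.93+o(1)+O(\delta)$ on
$(\sigma_i,\tilde N_i)$. This is less than $1$ if we first choose $\delta$
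small and then the norms $\tilde N_j$ close enough to the $N_j$.

Lemma \ref{lem:norm} now gives a regular norm on $X$. In formula (\ref{P})
for this norm, the first summand of $\theta_j$ contributes $\Pi_j$, by
Proposition \ref{prop:P} applied in $(\sigma_j,\tilde N_j)$. By
(\ref{exact}), $P_{\sigma_j}=P_j$.

\subsubsection{The varifolds}

Let $E$ be the $(k-1)$-dimensional image of $P_1+P_2+P_3$. Take a vector
$e\notin E$, and let $\mu$ be the restriction of $\Hm^k$ to the strip
$E+[0,1]e$. The varifold $V=\mu\otimes\frac13\sum_j\delta_{\sigma_j}$ has
density $1$, and it is stationary by Remark \ref{rem:prod}.

Let $V_r$ be the restriction of $V$ to $C_r+[0,1]e$, where $C_r\subset E$ is
a cube of side $r$. Then $\M(V_r)=cr^{k-1}$ with $c>0$. Integration by parts
along $E$ gives $\|\delta V_r\|=O(r^{k-2})$. Since
$(k-1)^2/k=k-2+1/k$, the ratio $\M(V_r)^{(k-1)/k}/\|\delta V_r\|$ tends to
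infinity with $r$. \qed

\section{Conclusion}

Minimal surfaces in normed spaces satisfy the Sobolev inequality, the
isoperimetric inequality and the quadratic lower area bound known from
Euclidean geometry, with constants depending only on the ambient dimension.
The only geometric input is that the averaged projection onto a $2$-plane has
norm at most $3/2$, which is less than its trace. In contrast, the
rectifiability theorem fails in every dimension $k\ge2$, and the
Michael--Simon inequality for varifolds fails for $k\ge100$.

We have not decided the inequality for $3\le k\le99$, and we have not tried
to optimize the number $100$. The varifolds of Theorem \ref{thm:high} are not
rectifiable, so the theorem leaves open whether the inequality can fail for
smooth submanifolds. We also do not know whether the constant in Theorem
\ref{thm:main} has to depend on $n$.

\end{document}
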